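\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Problem}

\newcommand{\T}{^\intercal}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathbb Z}

\title{Sign matrices at the threshold of Hadamard's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for almost all multiples $n$ of $4$, some matrix in $\{-1,1\}^{n\times n}$ has determinant at least $\bigl(1-\frac{(\log n)^C}{n}\bigr)n^{n/2}$. Up to the logarithmic factor, this is as close as one can get to Hadamard's bound without attaining it: a sign matrix with determinant larger than $\bigl(1-\frac1{17n}\bigr)n^{n/2}$ is a Hadamard matrix. Our matrices lie within polylogarithmic Frobenius distance of a multiple of an orthogonal matrix.
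\end{abstract}

\section{Introduction}

Upper bounds on the determinants of combinatorial matrices usually start from Hadamard's inequality. Matching lower bounds are much harder to come by, and the oldest case is still open. Let us call a matrix with entries in $\{-1,1\}$ a \emph{sign matrix}, and write $D(n)$ for the largest determinant of a sign matrix of order $n$.

\begin{question}\label{mainq}
If $n$ is a multiple of $4$, how close is $D(n)$ to Hadamard's bound $n^{n/2}$?
\end{question}

The bound is attained precisely by \emph{Hadamard matrices}, the sign matrices $H$ with $HH\T=nI$. Hadamard's conjecture, stated by Paley~\cite{paley}, asserts that they exist whenever $4\mid n$. Problem~\ref{mainq} also governs $0/1$-matrices, whose largest determinant in order $n-1$ is $2^{1-n}D(n)$. Bruhn and Rautenbach~\cite{br}, who study sparse and structured variants, single it out as the leading question of the area.

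The classical constructions reach only a thin set of orders; see de Launey and Gordon~\cite{dlg} and the recent survey~\cite{survey}. For other $n$, the standard lower bounds come from adding rows and columns to a Hadamard matrix of nearby order, or from deleting some, as in the work of Brent, Osborn and Smith~\cite{bos}. These bounds lose at least a constant factor.

Other approximate forms of the conjecture are known. Dong and Rudelson~\cite{dr} construct sign matrices of every order with bounded condition number, and Alexeev, Jasper and Mixon~\cite{ajm} make the condition number tend to~$1$. Young~\cite{young} finds $n-O(n^{3/4})$ pairwise orthogonal sign vectors of length $n$ whenever $4\mid n$.

We answer Problem~\ref{mainq} for almost all $n$, with a relative error of nearly $1/n$.

\begin{theorem}\label{detthm}
For every $A\geq 1$ there is a $C$ such that all but $O(X/(\log X)^A)$ of the multiples $n\leq X$ of $4$ satisfy
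\[
D(n)\geq\left(1-\frac{(\log n)^C}{n}\right)n^{n/2}.
\]
\end{theorem}

The theorem does not prove Hadamard's conjecture for these orders. It does, however, leave very little room between itself and the conjecture:

\begin{proposition}\label{gap}
Every sign matrix $H$ of order $n$ with $|\det H|>\left(1-\frac1{17n}\right)n^{n/2}$ is a Hadamard matrix.
\end{proposition}

We deduce Theorem~\ref{detthm} from a geometric statement. Let $\delta(n)$ be the least Frobenius distance $\|H-\sqrt n\,O\|_F$, taken over all sign matrices $H$ and all orthogonal matrices $O$ of order $n$. Hadamard's conjecture says that $\delta(n)=0$ whenever $4\mid n$.

\begin{theorem}\label{distthm}
For every $A\geq 1$ there is a $C$ such that all but $O(X/(\log X)^A)$ of the multiples $n\leq X$ of $4$ satisfy $\delta(n)\leq(\log n)^C$.
\end{theorem}

For comparison, the two matrices have Frobenius norm $n$, and changing a single sign moves $H$ by distance~$2$.

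In the next section we prove Proposition~\ref{gap}, derive Theorem~\ref{detthm} and outline the construction. Sections~\ref{primesec}--\ref{skewsec} supply its three ingredients, which are put together in Section~\ref{proofsec}.

\section{Discussion}

A sign matrix that fails to be Hadamard must fail by some margin. This is the reason for Proposition~\ref{gap}.

\begin{proof}[Proof of Proposition~\ref{gap}]
Suppose that $H$ is non-singular but not Hadamard. The symmetric integer matrices $E=HH\T-nI$ and $F=H\T H-nI$ are non-zero and have the same spectrum. Put $s=\|E\|_F^2=\|F\|_F^2$. Then
\[
nF=H\T EH-F^2.
\]
The entries of $H\T EH$ are at most $\sum_{i,j}|E_{i,j}|\leq s$ in absolute value, and those of $F^2$ are at most $s$ as well. Hence $s\geq n/2$.

The eigenvalues $\lambda_i$ of $E/n$ therefore satisfy $\sum\lambda_i=0$ and $\sum\lambda_i^2\geq\frac1{2n}$. As $\log(1+\lambda)\leq\lambda-\frac14\min\{\lambda^2,1\}$ for $\lambda>-1$, we obtain
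\[
|\det H|\,n^{-n/2}\leq\exp\left(-\tfrac1{16n}\right)\leq 1-\tfrac1{17n}.\qedhere
\]
\end{proof}

For a real square matrix $M$ with singular values $\sigma_i$ and for $\rho>0$, put
\[
d_\rho(M)=\Bigl(\sum_i(\sigma_i-\sqrt\rho)^2\Bigr)^{1/2}.
\]
This is the least distance from $M$ to a matrix $\sqrt\rho\,O$ with $O$ orthogonal. If $M$ has order at most $n$, then $|\sigma-\sqrt n|\leq|\sigma^2-n|/\sqrt n$ gives
\begin{equation}\label{dfacts}
d_n(M)\leq\max_i|\sigma_i^2-n|\qquad\text{and}\qquad d_n(M)\leq d_\rho(M)+|\rho-n|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{detthm} from Theorem~\ref{distthm}]
Let $H$ be a sign matrix with $d_n(H)=\delta(n)\leq\sqrt n/6$, and put $\lambda_i=\sigma_i^2/n-1$. Then $\sum\lambda_i=0$ and $|\lambda_i|\leq3|\sigma_i-\sqrt n|/\sqrt n\leq\frac12$. Thus
\[
\log\frac{(\det H)^2}{n^n}\geq\sum_i(\lambda_i-\lambda_i^2)\geq-\frac{9\delta(n)^2}{n}.\qedhere
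\]
\end{proof}

The same calculation shows that $\|HH\T-nI\|_F^2\leq9n\delta(n)^2$. So an average row of our matrices is exactly orthogonal to all but polylogarithmically many of the others.

\medskip
To prove Theorem~\ref{distthm}, we split $\mathbb R^n$ into three orthogonal subspaces and let a different matrix act on each.
\begin{itemize}
\item The first matrix consists of copies of a Paley conference matrix. It accounts for the residue of $n$ modulo a power of two, and in particular lets us reach $n\equiv4\pmod 8$.
\item The second has an adjustable order, which makes the dimensions add up to exactly $n$.
\item The third fills the positions that the other two leave empty.
\end{itemize}
The sum is a sign matrix outside a corner of polylogarithmic size. The idea of letting matrices of slightly different orders act on complementary subspaces can be seen in Miyamoto's construction~\cite{miy}.

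We need the following classical matrices.
\begin{itemize}
\item For every odd prime $q$ there is a Hadamard matrix of order $2(q+1)$, which can be taken symmetric if $q\equiv1\pmod4$. There is also a \emph{conference matrix} of order $q+1$: it has zero diagonal, entries $\pm1$ elsewhere, and orthogonal rows~\cite{paley}.
\item For every prime power $\gamma\equiv1\pmod4$ there is a symmetric matrix $S$ of order $\gamma$ with zero diagonal and entries $\pm1$ elsewhere, such that $SJ=0$ and $S^2=\gamma I-J$~\cite{paley}. Here $J$ is the all-ones matrix.
\item For every odd $r$ there is a symmetric Hadamard matrix of order $4r^4$ (Muzychuk and Xiang~\cite{mx}).
\end{itemize}
Call an integer \emph{special} if it has the form $s=r^4(q+1)$ for odd primes $r$ and $q$. Kronecker products show that
\begin{equation}\label{special}
\text{there is a Hadamard matrix of order $8s$, and a symmetric one if $q\equiv1\!\!\pmod 4$.}
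\end{equation}
Throughout, $X$ is large and $\LL=\log X$. Implied constants may depend on the fixed exponents $A$ and $B$. A quantity is \emph{small} if its absolute value is at most $\LL^{O(1)}$.

\section{Multiples of primes in short intervals}\label{primesec}

It is not known that almost all intervals of small length contain a prime. It suffices for us that they contain a small multiple of a prime. The proof follows the method of Matom\"aki and Radziwi\l\l~\cite{mr} and Ter\"av\"ainen~\cite{ter}.

\begin{lemma}\label{primelem}
For every $A\geq1$ there is a $C$ with the following property. Let $R=\LL^C$, $k\in\{4,8\}$ and $Q\leq\LL^A$. Then there is a $\kappa$ coprime to $Q$ such that, whenever $\rho$ is coprime to $Q$ and $X^{1/2}\leq Y\leq X$, all but $O(Y/\LL^A)$ of the positive integers $y\leq Y$ satisfy
\[
r^kq\leq y<r^k(q+1)
\]
for some odd primes $r\in[R,2R]$ and $q$ with $r\equiv\kappa$ and $q\equiv\rho\pmod Q$.
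\end{lemma}

We first list the standard estimates that we use; see~\cite[Chapters~5, 8 and~9]{ik} and~\cite[Chapters~7 and~9]{mont}. Let $F(t)=\sum_{n\in\mathcal I}a_nn^{-it}$ for an interval $\mathcal I\subseteq[1,M]$. Let $\mathcal T\subseteq[-T,T]$ be \emph{separated}, which means that its points are at least $1$ apart. Then
\begin{align}
\int_{-T}^T|F(t)|^2\,dt&\ll(T+M)\sum|a_n|^2,\label{mv}\\
\sum_{t\in\mathcal T}|F(t)|^2&\ll(T+M)\log(2M)\sum|a_n|^2,\label{dmv}\\
\sum_{t\in\mathcal T}|F(t)|^2&\leq\sum|a_n|^2\cdot\max_{t\in\mathcal T}\sum_{t'\in\mathcal T}\Bigl|\sum_{n\in\mathcal I}n^{i(t-t')}\Bigr|.\label{hm}
\end{align}
Next, let $X^{1/4}\leq N\leq X$, $N^{1/5}\leq M\ll N$ and $1\leq|t|\leq N^2$. Let $\mathcal I\subseteq[M,2M]$ be an interval, and let $\chi$ be a Dirichlet character of small modulus. For an absolute constant $c_0>0$ and every fixed $B$,
\begin{equation}\label{pointwise}
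\sum_{n\in\mathcal I}\chi(n)n^{-it}\ll\frac M{|t|}+\frac M{N^{c_0}}\qquad\text{and}\qquad
\sum_{n\in\mathcal I}\frac{\Lambda(n)\chi(n)}{n^{1+it}}\ll\frac1{|t|}+\frac1{\LL^B}.
\end{equation}
The first bound comes from van der Corput's estimates, applied in each residue class. The second comes from the Vinogradov--Korobov zero-free region and Siegel's theorem.

\begin{proof}[Proof of Lemma~\ref{primelem}]
Choose $\kappa$ so that the set $\mathcal R$ of primes $r\equiv\kappa\pmod Q$ in $[R,2R]$ has at least $R/\LL^{A+1}$ elements. It suffices to count the exceptional $y$ in $[Y,2Y]$ for $X^{1/3}\leq Y\leq X$. Put
\[
N=Y/R^k,\qquad\Delta=\LL^{3A+30},\qquad\varepsilon=\frac1{10N},\qquad\varepsilon_0=\Delta^{-2}.
\]
For $u\in\mathcal J=[\log Y,\log3Y]$ and $\theta\in\{\varepsilon,\varepsilon_0\}$ let
\[
f_\theta(u)=\frac1{\theta|\mathcal R|}\sum_{r\in\mathcal R}\ \sum_{\substack{n\equiv\rho\ (\mathrm{mod}\ Q)\\0\leq u-\log(r^kn)<\theta}}\frac{\Lambda(n)}n.
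\]
Only $n\in[N/1000,3N]$ occur here. If a prime $q$ contributes to $f_\varepsilon(\log v)$, then $r^kq\leq v<r^k(q+1)$. So if $y$ is exceptional, only proper prime powers contribute for $v\in[y,y+1)$. Their total contribution to $\int_{\mathcal J}f_\varepsilon$ is $O(N^{-1/2})$. On the other hand, $f_{\varepsilon_0}=(1+o(1))/\varphi(Q)$ throughout $\mathcal J$, by the Siegel--Walfisz theorem. It is therefore enough to prove
\begin{equation}\label{variance}
\int_{\mathcal J}|f_\varepsilon-f_{\varepsilon_0}|^2\ll\LL^{-3A}.
\end{equation}

Write the congruence as an average over the characters $\chi$ modulo $Q$. With $U=N^{1/4}$, Vaughan's identity says that, for $n>U$,
\[
\Lambda=\mu_{\leq U}*\log-(\mu_{\leq U}*\Lambda_{\leq U})*1+(\mu_{>U}*1)*\Lambda_{>U}.
\]
Thus, on the relevant range, $\Lambda$ is a sum of $O(\LL)$ convolutions $\alpha*\beta$. Here $\alpha$ and $\beta$ are supported on intervals within $[M_1,2M_1]$ and $[M_2,2M_2]$, we have $M_1M_2\asymp N$ and $|\alpha(n)|\ll\tau(n)\LL$, and one of the following holds:
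\begin{enumerate}[\rm(I)]
\item $\beta$ equals $1$ or $\log$ on its interval, and $M_2\gg N^{1/2}$; or
\item $\beta$ equals $\Lambda$ on its interval, and $M_1,M_2\gg N^{1/4}$.
\end{enumerate}
Fix $\chi$, $\alpha$ and $\beta$, and put
\[
F_1(t)=\sum\frac{\alpha(n)\chi(n)}{n^{1+it}},\qquad F_2(t)=\sum\frac{\beta(n)\chi(n)}{n^{1+it}},\qquad P(t)=\frac1{|\mathcal R|}\sum_{r\in\mathcal R}r^{-ikt}.
\]
Consider the corresponding part of $f_\varepsilon-f_{\varepsilon_0}$ on the whole real line. Its Fourier transform is $F_1F_2PK$, where
\[
K(t)=\int_0^1(e^{-i\varepsilon tv}-e^{-i\varepsilon_0tv})\,dv\ll\min\{1,\ \varepsilon_0|t|,\ N/|t|\}.
\]
By Plancherel's theorem and the triangle inequality, \eqref{variance} follows once we show
\begin{equation}\label{goal}
\int_{\mathbb R}|F_1F_2PK|^2\ll\LL^{12}/\Delta.
\end{equation}

The coefficients of $F_1F_2$ are $O(\tau_3(n)\LL^2/n)$, so \eqref{mv} gives $\int_{-T}^T|F_1F_2|^2\ll(1+T/N)\LL^{12}$. Together with $|P|\leq1$ and the bound on $K$, this settles three ranges: $|t|\leq\Delta$; $|t|\geq N\Delta$, after a dyadic splitting; and those $|t|\leq N\Delta$ with $|P(t)|\leq1/\Delta$. For the rest of the integral it suffices to bound $\sum_{t\in\mathcal T}|F_1F_2|^2$ for every separated set
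\[
\mathcal T\subseteq\{t:\Delta\leq|t|\leq N\Delta,\ |P(t)|>1/\Delta\}.
\]
Apply \eqref{dmv} to $P^j$ at the points $kt$, where $j=\lceil\log(N\Delta)/\log R\rceil$. The squares of the coefficients of $P^j$ sum to at most $j!/|\mathcal R|^j$. Hence
\[
|\mathcal T|\ll\LL\bigl(2Rj\Delta^2/|\mathcal R|\bigr)^j\leq\LL\Delta^{3j}\leq\LL N^{6(3A+30)/C}.
\]
We choose $C$ so large that $|\mathcal T|\ll N^{c_0}$.

In case (I) we have $F_1\ll\LL^2$. By \eqref{pointwise} and partial summation, $F_2\ll\LL(1/|t|+N^{-c_0})$. The sum over $\mathcal T$ is thus $O(\LL^6/\Delta)$.

In case (II), \eqref{pointwise} gives $F_2\ll1/\Delta$ on $\mathcal T$. Moreover, \eqref{hm} and \eqref{pointwise} give
\[
\sum_{t\in\mathcal T}|F_1(t)|^2\ll\frac{\LL^5}{M_1}\cdot M_1\bigl(\LL+|\mathcal T|N^{-c_0}\bigr)\ll\LL^6.
\]
This proves \eqref{goal} in both cases.
\end{proof}

\section{Orders divisible by a power of two}\label{weavesec}

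We next treat orders that are divisible by a suitable small power of two. For this we weave, in the sense of Craigen~\cite{weave}, Hadamard matrices of slightly different orders.

\begin{lemma}\label{weavelem}
For every $A\geq1$ there is a small power of two $a=a(X)$ with the following property. For every fixed $B$ and all but $O(X/\LL^A)$ integers $n\in[X,2X]$, the number $\delta(c)$ is small for every multiple $c$ of $16a$ with $|c-n/16|\leq\LL^B$.
\end{lemma}

Note that $a$ does not depend on $B$.

\begin{proof}
For suitable small $W$ and $W'$, let $\mathcal E$ be the set of positive integers $y$ for which one of the following fails.
\begin{enumerate}[\rm(i)]
\item There are special numbers $s_-<y<s_+$ within distance $W$ of $y$.
\item For every even $Q\leq2W$, every even residue modulo $Q$ is represented by a sum of two special numbers within distance $W'$ of $y$.
\end{enumerate}
We can choose $W$ and $W'$ so that $|\mathcal E\cap[1,Y]|\ll Y/\LL^A$ for $X^{1/2}\leq Y\leq X$. For (i), apply Lemma~\ref{primelem} with $k=4$ and $Q=1$ to $y$ and $y-W$, where $W=\lceil17R^4\rceil$. For (ii), apply it again with a larger exponent in place of $A$, and take the union of the exceptional sets over all $Q\leq 2W$ and all $\rho$. This gives special numbers in every class $\kappa^4(\rho+1)$, which suffices because every even residue is a sum of two reduced residues.

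Let $a$ be the least power of two with $a-4\geq2W+2W'$. Put $T=\lceil\LL^B\rceil+a$ and $y=\lfloor n/(128a^2)\rfloor$. By double counting, for all but $O(X/\LL^A)$ values of $n$, we have $y\notin\mathcal E$ and fewer than $T/2$ elements of $\mathcal E$ lie within distance $2T$ of $y$. Fix such an $n$, and write $c=8as$. Then $s$ is even and $s=ay+b$ with $|b|\leq T$.

We claim that $s=s_1+\dots+s_a$ for special numbers $s_i$ such that each $s_i-y$ is small. There is a $u\in\{1,\dots,T\}$ for which neither $y+u$ nor $y+b-u$ lies in $\mathcal E$. Choose special numbers $s_1$ and $s_2$ within distance $W$ of these two integers. Let $Q=s_+-s_-$. By (ii), choose $s_3$ and $s_4$ such that
\[
s'=s-s_1-s_2-s_3-s_4\equiv(a-4)s_-\pmod Q.
\]
As $|s'-(a-4)y|\leq2W+2W'\leq a-4$, the number $s'$ lies between $(a-4)s_-$ and $(a-4)s_+$. So it is a sum of $a-4$ terms from $\{s_-,s_+\}$, which proves the claim.

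Index the $s_i$ by $\ZZ_a$. By \eqref{special} there are Hadamard matrices $H_i$ of order $h_i=8s_i$. Let $h=\min h_i$. Take pairwise disjoint sets $B_i$ and $D_i$, $i\in\ZZ_a$, with $|B_i|=h$ and $|D_i|=h_i-h$. Together they contain $\sum h_i=c/a$ elements, which we call \emph{labels}.

Let $M$ be the direct sum of $a^2$ blocks, one for each $(i,j)\in\ZZ_a^2$. Block $(i,j)$ is a copy of $H_{i+j}$ whose rows are labelled by $B_i\cup D_{i+j}$ and whose columns are labelled by $B_j\cup D_{i+j}$. Then $M$ has order $c$, and every label is carried by exactly $a$ rows and $a$ columns. Moreover, unless both labels lie in $D=\bigcup D_i$, exactly one non-zero entry of $M$ has a given row label and a given column label.

Let $U$ act as a Hadamard matrix of order $a$ on the rows of each label, and let $V$ do the same for the columns. Outside a corner of order $a|D|$, every entry of $UMV$ is $\pm1$. Inside the corner, the entries are at most $a$ in absolute value. The squared singular values of $UMV$ are the numbers $a^2h_i$, which differ from $c$ by small amounts. So $d_c(UMV)$ is small by \eqref{dfacts}, and it stays small when we replace the corner by ones.
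\end{proof}

\section{Filling the remaining positions}\label{skewsec}

In this section we construct a skew-symmetric matrix with prescribed support and prescribed kernel. We combine Golay sequences by means of anticommuting matrices, an idea that goes back to Craigen~\cite{signed}. The skew-symmetric form of the method, and the blocks $M_i^\pm$, $M_3$ and $M_4$ below, are adapted from Young~\cite{young}.

Let
\[
f_0=\tbinom11\otimes\tbinom11,\quad f_1=\tbinom11\otimes\tbinom1{-1},\quad f_2=\tbinom1{-1}\otimes\tbinom11,\quad f_3=\tbinom1{-1}\otimes\tbinom1{-1},
\]
and put $\Phi_i=f_if_i\T$. Thus $\Phi_i^2=4\Phi_i$, and $\Phi_i\Phi_j=0$ for $i\neq j$. Also let
\[
\zeta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\xi=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\iota=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The next lemma rests on three matrices of order $16$, whose existence Young attributes to Kolpakov. We give explicit ones.

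\begin{lemma}\label{commlem}
For every graph on $\{1,\dots,m\}$ there are symmetric Hadamard matrices $H_1,\dots,H_m$ of order $16^m$ such that $H_i$ and $H_j$ anticommute if $ij$ is an edge, and commute otherwise.
\end{lemma}
\begin{proof}
For each row of the following table, let $Y_j=\sum_{i=0}^3\Phi_i\otimes P_i$.
\[
\begin{array}{c|cccc}
&P_0&P_1&P_2&P_3\\\hline
Y_0&I\otimes I&I\otimes\xi&\xi\otimes I&\xi\otimes\xi\\
Y_1&\zeta\otimes I&\xi\otimes\xi&\xi\otimes\zeta&I\otimes\xi\\
Y_2&\xi\otimes I&\zeta\otimes\xi&\xi\otimes\xi&\zeta\otimes\zeta
\end{array}
\]
Each row consists of symmetric signed permutation matrices with disjoint supports, so $Y_j$ is a symmetric Hadamard matrix. Checking column by column, we see that $Y_1$ and $Y_2$ anticommute and that both commute with $Y_0$.

Let $H_i$ be a Kronecker product of $m$ factors. Its $i$th factor is $Y_1$. Its $j$th factor is $Y_2$ if $j<i$ and $ij$ is an edge. All other factors are $Y_0$. For $j<i$, only the $j$th factors of $H_i$ and $H_j$ can fail to commute, and they anticommute exactly when $ij$ is an edge.
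\end{proof}

Let $\gamma\equiv1\pmod4$ be a prime power and $N$ a positive integer, and put $g=2\gamma$ and $L=64N$. We use the index set
\[
\Omega=\ZZ_\gamma\times\ZZ_2^6\times\{1,\dots,N\}\times\ZZ_2^2\times\mathbb F_\gamma,\qquad|\Omega|=g^2L.
\]
An index $(x,v,p,w,z)$ has \emph{cell} $(x,v_1)$, \emph{point} $(v_2,\dots,v_6,p,w_2)$ and \emph{class} $(v_1,v_2)$. There are $g$ cells and $L$ points, and exactly $g$ indices have a given cell and a given point. A position in $\Omega\times\Omega$ has
\begin{itemize}
\item \emph{type 1} if its two indices have the same cell;
\item \emph{type 2} if their classes differ by $(1,1)$; and
\item \emph{type 3} otherwise.
\end{itemize}

Consider the space $\mathbb R^4\otimes\mathbb R^\gamma$ that belongs to the coordinates $(w,z)$. It is the orthogonal sum of
\[
\langle f_0,f_1\rangle\otimes\mathbf 1,\qquad f_3\otimes\mathbb R^\gamma\qquad\text{and}\qquad\bigl(\langle f_0,f_1\rangle\otimes\mathbf 1^\perp\bigr)\oplus\bigl(f_2\otimes\mathbb R^\gamma\bigr).
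\]
Tensoring with the remaining coordinates gives a decomposition $\mathbb R^\Omega=V_1\oplus V_2\oplus V_3$. With Paley's matrix $S$ of order $\gamma$, define
\[
\Sigma=I\otimes\tfrac12\bigl((\Phi_0+\Phi_1)\otimes S+(\Phi_2+\Phi_3)\otimes I\bigr).
\]
This matrix is symmetric. Its entries are $\pm1$ where the two indices have the same cell and the same point, and $0$ elsewhere. It vanishes on $V_1$, equals $2I$ on $V_2$, and has operator norm $2\sqrt\gamma$.

\begin{lemma}\label{skewlem}
Let $N=16^mh$, where $m\geq68\log_2\gamma+16$ and $h$ is the order of a symmetric Hadamard matrix. Then there is a skew-symmetric matrix $G$ on $\Omega$ such that
\begin{enumerate}[\rm(i)]
\item $G$ has entries $\pm1$ in the positions of type~3, and $0$ elsewhere;
\item $G$ commutes with $\Sigma$; and
\item $GG\T$ is $g^2L$ times the orthogonal projection onto $V_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
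The eight matrices
\[
M_i^\pm=\Phi_i\otimes S\pm\Phi_2\otimes I\quad(i=0,1,2),\qquad M_3=\Phi_2\otimes(J-2I),\qquad M_4=\Phi_2\otimes J
\]
are symmetric sign matrices of order $4\gamma$. They commute with each other and with the last factor of $\Sigma$. Give \emph{multiplicity} $8\gamma$ to each of $M_0^\pm$ and $M_1^\pm$, multiplicity $8(\gamma-3)$ to each of $M_2^\pm$, and multiplicities $12$ and $4$ to $M_3$ and $M_4$. We have
\begin{align*}
(M_i^+)^2+(M_i^-)^2&=8\Phi_i\otimes(\gamma I-J)+8\Phi_2\otimes I,\\
12M_3^2+4M_4^2&=64\Phi_2\otimes(3I+(\gamma-3)J).
\end{align*}
So the sum of the eight squares, taken with multiplicities, equals
\begin{equation}\label{squares}
64\gamma(\Phi_0+\Phi_1)\otimes(\gamma I-J)+64\gamma^2\Phi_2\otimes I=256\gamma^2\Pi,
\end{equation}
where $\Pi$ projects onto the third summand of $\mathbb R^4\otimes\mathbb R^\gamma$.

The type of a position depends only on the difference $(x,v)\in\ZZ_\gamma\times\ZZ_2^6$ of the first two coordinates of its indices. Type~3 means that
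\begin{equation}\label{diffs}
x\neq0\text{ and }(v_1,v_2)\neq(1,1),\qquad\text{or}\qquad x=0\text{ and }(v_1,v_2)=(1,0).
\end{equation}
We construct skew-symmetric $\{-1,0,1\}$-matrices $U_j$ on $\ZZ_\gamma\times\ZZ_2^6$ whose supports partition the positions with these differences. Each $U_j$ will be assigned to one of the eight matrices, in such a way that $\sum U_jU_j\T=tI$ when we sum over the $U_j$ assigned to a matrix of multiplicity~$t$. For a binary vector $v$, write $\xi^v=\xi^{v_1}\otimes\xi^{v_2}\otimes\cdots$.

For $x=0$, take the $16$ signed permutation matrices $I\otimes\iota\otimes I\otimes\xi^v$ with $v\in\ZZ_2^4$. Assign twelve of them to $M_3$ and four to $M_4$.

For $x\neq0$, split the $24$ vectors $v\in\ZZ_2^5$ with $(v_1,v_2)\neq(1,1)$ into twelve pairs. For each pair take a copy of the interval $\{1,\dots,\frac{\gamma-1}2\}$. The total length of these copies is $6(\gamma-1)=4\gamma+2(\gamma-3)$. With at most five cuts, we distribute them so that each of $M_0^\pm$ and $M_1^\pm$ receives total length $\gamma$, and each of $M_2^\pm$ receives total length $\gamma-3$. Then we cut each of the at most $17$ resulting intervals into at most $\log_2\gamma$ intervals whose lengths are powers of two.

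Consider one of these intervals, say of length $\ell$, and let it belong to the pair $\{v,v'\}$. Placing a Golay pair of length $\ell$ on it gives circulants $T$ and $T'$ of order $\gamma$ with $TT\T+T'{T'}\T=2\ell I$. Their first rows are $\pm1$ on the interval and $0$ elsewhere. Take the matrices
\[
(T-T\T)\otimes\xi^v\otimes I\qquad\text{and}\qquad(T+T\T)\otimes\xi^v\otimes\iota,
\]
and the two matrices formed in the same way from $T'$ and $v'$. Their contributions $U_jU_j\T$ add up to $8\ell I$. Assign all four to the matrix that received the interval.

This covers \eqref{diffs} exactly once, gives the right multiplicities, and uses at most $m$ matrices $U_j$. Any two of them commute or anticommute. By Lemma~\ref{commlem}, there are symmetric Hadamard matrices $H_j$ of order $16^m$ such that the matrices $U_j\otimes H_j$ pairwise anticommute. Let $H$ be a symmetric Hadamard matrix of order $h$, let $M_{(j)}$ be the matrix to which $U_j$ is assigned, and put
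\[
G=\sum_jU_j\otimes H_j\otimes H\otimes M_{(j)}.
\]
Then $G$ is skew-symmetric and satisfies (i) and (ii). Its summands anticommute, so \eqref{squares} yields
\[
GG\T=N\sum_jU_jU_j\T\otimes I\otimes M_{(j)}^2=256\gamma^2N\,(I\otimes\Pi).
\]
As $256\gamma^2N=g^2L$, this is (iii).
\end{proof}

\section{Proof of Theorem~\ref{distthm}}\label{proofsec}

It suffices to consider multiples $n$ of $4$ in $[X,2X]$. We choose the parameters in three steps, and discard $O(X/\LL^A)$ values of $n$ in each. Let $a$ be as in Lemma~\ref{weavelem}.

First, apply Lemma~\ref{primelem} with $k=8$, $Q=32a$ and $y=n/4$. We use an exponent in place of $A$ that is large enough to permit a union over all $\rho$. For a given $n$ we take $\rho\equiv\kappa^{-4}\frac n2-1\pmod Q$, which is odd. We obtain a small prime $r$ and a prime $q$ such that, with $\gamma=r^4$ and $g=2\gamma$,
\begin{equation}\label{par1}
g^2q\leq n<g^2(q+1)\qquad\text{and}\qquad g(q+1)\equiv n\pmod{64a}.
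\end{equation}

Second, let $m=\lceil68\log_2\gamma+16+\log_2a\rceil$, so that $16^m$ is small. Apply Lemma~\ref{primelem} with $k=4$, $Q=4$ and $\rho=1$, now with an exponent large enough to permit a union over all possible $r$. If $R'$ is the resulting value of $R$, we use the lemma at
\[
y=\left\lfloor\frac n{2^9\,16^mg^2}\right\rfloor-\lceil17R'^4\rceil.
\]
It gives a special number $s\in(y,y+16R'^4]$ for which, by \eqref{special}, there is a symmetric Hadamard matrix of order $h=8s$. Put $N=16^mh$, $L=64N$ and $e=q+1-L$. Then $64a$ divides $L$, and $e$ is even, small and at least~$2$.

Third, put $c_1=g^2L/16$, and define $c$ by
\begin{equation}\label{dimension}
n=g^2L+ge+4(c-c_1).
\end{equation}
By \eqref{par1}, we have $ge\leq g^2(e-1)\leq n-g^2L<g^2e$. Thus $c\geq c_1$, and both $c-c_1$ and $c-n/16$ are small. Moreover,
\[
4c=n-g(q+1)-(3\gamma^2-g)L\equiv0\pmod{64a}.
\]
By Lemma~\ref{weavelem}, we may assume that there is a sign matrix $Z$ of order $c$ for which $d_c(Z)$ is small.

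\medskip
Let $\Omega$, $V_1$, $V_2$, $V_3$, $\Sigma$ and $G$ be as in Section~\ref{skewsec}. In view of \eqref{dimension}, we can index $\mathbb R^n$ by a disjoint union $\Omega\cup\Omega_1\cup\Omega_2$ with $|\Omega_1|=ge$ and $|\Omega_2|=4(c-c_1)$. Then
\begin{equation}\label{split}
\mathbb R^n=\bigl(V_1\oplus\mathbb R^{\Omega_1}\bigr)\oplus\bigl(V_2\oplus\mathbb R^{\Omega_2}\bigr)\oplus V_3.
\end{equation}
Extend $G$ by zeros. Extend $\Sigma$ by $0$ on $\mathbb R^{\Omega_1}$ and by $2I$ on $\mathbb R^{\Omega_2}$. We now define a matrix on each of the first two summands of \eqref{split}, and let it vanish on the other summands.

\medskip
\emph{The first summand.} For every cell $i$ and point $p$, let $u_{i,p}$ be the normalised indicator vector of the $g$ indices with this cell and this point. These vectors form an orthonormal basis of $V_1$.

Introduce $e$ new points, grouped in pairs $\{p,p'\}$, and reserve $2g$ coordinates of $\Omega_1$ for each pair. There is a Hadamard matrix of order $2g=4r^4$. On the reserved coordinates we can therefore choose an orthonormal basis $u_{i,p},u_{i,p'}$, with $i$ running over the cells, such that all vectors $(u_{i,p}\pm u_{i,p'})/\sqrt2$ have entries $\pm1/\sqrt{2g}$ there.

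Index a conference matrix $K$ of order $q+1=L+e$ by the old and new points, and put
\[
P=g\sum_i\sum_{p,p'}K_{p,p'}\,u_{i,p}u_{i,p'}\T.
\]
On the first summand, all singular values of $P$ equal $g\sqrt q$. Within $\Omega\times\Omega$, the matrix $P$ has entries $\pm1$ where the two indices have the same cell but different points, and $0$ elsewhere. In $\Omega\times\Omega_1$ and $\Omega_1\times\Omega$, the contributions of two paired points combine, and every entry is
\[
\pm\,g\cdot\frac1{\sqrt g}\cdot\frac{\sqrt2}{\sqrt{2g}}=\pm1.
\]

\emph{The second summand.} The space $V_2$ has an orthonormal basis that consists of copies of $f_3/2$, one for each $(x,v,p,z)$. Each class $i\in\ZZ_2^2$ contains $c_1$ of them; call them $b_{i,1},\dots,b_{i,c_1}$. For every $j$ with $c_1<j\leq c$, reserve four coordinates of $\Omega_2$, and let the four vectors $b_{i,j}$ be the copies of $f_0/2,\dots,f_3/2$ on these coordinates. With $\bar\imath=i+(1,1)$, put
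\[
F=4\sum_{i\in\{(0,0),(0,1)\}}\ \sum_{j,j'=1}^cZ_{j,j'}\bigl(b_{i,j}b_{\bar\imath,j'}\T-b_{\bar\imath,j'}b_{i,j}\T\bigr).
\]
The matrix $F$ is skew-symmetric. Its singular values on the second summand are those of $4Z$, each taken four times. Within $\Omega\times\Omega$, it has entries $\pm1$ in the positions of type~2, and $0$ elsewhere. All its entries in $\Omega\times\Omega_2$ and $\Omega_2\times\Omega$ are $\pm1$.

\medskip
Now let
\[
M=P+F+G+\Sigma.
\]
The positions of type~1 are filled by $P$ and $\Sigma$, those of type~2 by $F$, and those of type~3 by $G$. Hence every entry of $M$ outside the corner $(\Omega_1\cup\Omega_2)^2$ is $\pm1$. The corner has small order. Its entries are at most $g$ in absolute value when it is written in the orthonormal bases chosen above, so its Frobenius norm is small. Thus $M$ lies at small distance from a sign matrix.

It remains to see that $d_n(M)$ is small. The matrix $M$ preserves each summand of \eqref{split}, so we can treat them separately, using \eqref{dfacts}.
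\begin{itemize}
\item On the first summand, $M=P$. Its squared singular values equal $g^2q$, which is within $g^2$ of~$n$.
\item On the second, $M=F+2I$, so that $MM\T=FF\T+4I$. The function $t\mapsto\sqrt{t^2+4}$ is $1$-Lipschitz. Hence $d_{16c+4}$ is at most $8d_c(Z)$ on this summand. Both $d_c(Z)$ and $16c+4-n$ are small.
\item On the third, $M=G+\Sigma$. As $G$ is skew-symmetric and commutes with the symmetric matrix $\Sigma$, we have $MM\T=g^2L\,I+\Sigma^2$. The eigenvalues of this matrix are within $g^2e+4\gamma$ of $n$.
\end{itemize}
So $d_n(M)$ is small, and therefore $\delta(n)$ is small as well.\qed

\end{document}
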